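# When is emptiness of first-order alternating automata decidable? A dichotomy for all data domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iosif and Xu gave a semi-algorithm, with no termination guarantee, for emptiness of first-order alternating automata. Binary states or unrestricted quantifiers make this problem undecidable over every infinite data domain. We classify the remaining case of monadic states and existential quantifiers. Emptiness is decidable if and only if the domain has a decidable existential theory and its finitely labelled finite substructures are well-quasi-ordered. The main step is a structure theorem in arbitrary arity: a hereditary class is labelled well-quasi-ordered exactly when it does not define arbitrarily long shortest paths. This also proves Lasota's WQO Dichotomy Conjecture for Petri nets with data.

## 1. Introduction

### The model

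Let D be an infinite relational structure with a finite or effectively given countable signature. Equality is always available.

A *first-order alternating automaton* over D [1] has a finite alphabet, a finite tuple x̄ of input variables, and finitely many *states*. States are predicate symbols, and some are *final*. The automaton has an initial sentence ι and a formula ψ_{q,a}(ȳ,x̄) for each state q and letter a. States occur only positively in these formulas.

A *run* on a data word (a₁,ν₁)…(aₙ,νₙ) is a sequence I₀,…,Iₙ of interpretations of the states such that:

- I₀ satisfies ι;
- whenever q(d̄) holds in I_{k−1}, the formula ψ_{q,a_k}(d̄,ν_k) holds in I_k.

The run *accepts* if no non-final state holds anywhere in Iₙ. This is the semantics given by the acceptance formula of [1].

The automaton is *monadic* if all states have arity at most one. It is *existential* if its formulas are built from data literals and state atoms using ∧, ∨ and ∃. Function symbols, as used in [1], can be replaced by their graphs without leaving this class. Arbitrary first-order data constraints can be allowed by naming them as relations of D.

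### Previous results

The main result of Iosif and Xu [1] is a sound emptiness semi-algorithm. It assumes witness-producing quantifier elimination and Lyndon interpolation, and it may diverge on empty automata.

Already over pure equality, emptiness is undecidable with binary states [2], and with monadic states and unrestricted quantifiers [3]. Decidability is known for monadic models over equality [2,4], for guessing over equality and order [5], and over homogeneous domains satisfying a well-quasi-order (WQO) condition [6].

Lasota [7] conjectured that, for homogeneous domains, the WQO condition is also necessary. He stated this for Petri nets with data and noted that it could equally be stated for one-register automata. The conjecture was confirmed for homogeneous graphs and digraphs, and for strongly homogeneous 3-graphs (see [8]).

Call a class of finite structures *labelled-WQO* if, for every finite label set, its labelled members are WQO under label-preserving embeddings. Call it *∀-WQO* if this holds for every WQO of labels, with embeddings allowed to increase labels.

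Dumas and Lopez [9] proved that a hereditary class of graphs of bounded clique-width is ∀-WQO unless it existentially transduces all paths. Duron, Mählmann and Toruńczyk [10] proved that hereditary graph classes that are WQO with two labels have bounded clique-width. Together these results settle Pouzet's conjectures on labelled WQO [11] for graphs. They do not treat higher arities.

### New results

The *age* of a structure is the class of finite structures that embed in it. Call D *tame* if every reduct of D to a finite signature has a labelled-WQO age.

**Theorem A.** *For every infinite D, the following are equivalent.*

1. *Emptiness is decidable for monadic existential automata over D.*
2. *Emptiness is decidable for monadic quantifier-free automata over D.*
3. *D is tame and its existential theory is decidable.*

*When these hold, one can compute for every empty monadic existential automaton a positive existential inductive invariant that proves its emptiness.*

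No homogeneity, quantifier elimination or interpolation is assumed. The implication 3 ⇒ 1 uses the standard method of well-structured systems [12]. The main contribution is the converse, which rests on Theorem B.

A class is *hereditary* if it is closed under isomorphism and substructures. A class 𝒞 has *long paths* if there is a quantifier-free formula θ(x̄,ȳ), with |x̄|=|ȳ|=d and possibly with extra unary predicates, that has the following property. For every n, some expansion of some A∈𝒞 has two tuples whose distance in the digraph defined by θ on A^d is finite and at least n.

**Theorem B.** *For a hereditary class 𝒞 in any finite relational signature, the following are equivalent:*

- *(a) 𝒞 is labelled-WQO;*
- *(b) 𝒞 is ∀-WQO;*
- *(c) 𝒞 has no long paths.*

**Corollary C (the WQO Dichotomy Conjecture).** *Let D be a countably infinite homogeneous structure in a finite relational signature, with decidable age. If its age is ∀-WQO, then termination, boundedness and coverability are decidable for Petri nets with data D, as shown in [7]. Otherwise all three are undecidable.*

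We do not claim that two labels suffice in Theorem B(a), as they do for graphs.

Sections 2–6 prove Theorem B. Section 7 proves undecidability, and Section 8 gives the decision procedure.

**Sources of ideas.** Paths were proposed as the obstruction to labelled WQO for graphs in [13]. The route through bounded width follows [9,10], and the pigeonhole step of Lemma 3 has a counterpart in [10]. Decomposing a structure along an indiscernible sequence comes from Shelah's theory of monadic dependence (see [14]). Lemmas 10 and 11 adapt arguments of [15] and [16]. Paths are used to simulate counters in [7,8].

## 2. Conventions and the easy implications

In Sections 2–6, 𝒞 is a hereditary class in a finite relational signature, and r≥2 bounds the arities. *Type* always means atomic type, including equalities. We write x̄ ≡_Z ȳ if x̄ and ȳ satisfy the same atomic formulas with parameters in Z.

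The implication (b) ⇒ (a) is trivial.

For (a) ⇒ (c), suppose that expansions Aₙ contain tuples sₙ,tₙ at strictly increasing finite θ-distances. Label each element by its unary predicates and by the positions at which it occurs in sₙ and tₙ. A labelled embedding A_m→Aₙ sends paths from s_m to t_m to paths from sₙ to tₙ. So no such embedding exists for m<n.

**Until the end of Section 6 we assume (c) and prove (b).** We use (c) in the following form.

> **(BD)** For every existential formula, possibly with parameters and extra unary predicates, the finite distances in the digraphs it defines on expansions of members of 𝒞 are uniformly bounded.

To deduce this for ∃z̄ θ(x̄,ȳ,z̄,p̄), put an arc from (x̄,z̄,p̄) to (x̄′,z̄′,p̄′) when p̄=p̄′ and θ(x̄,x̄′,z̄′,p̄) holds. This digraph is defined without quantifiers. Paths lift to it and project from it.

## 3. Cuts

For disjoint sets Y,Z in a structure, say that P⊆Y *represents Y over Z* if every tuple in Y^r is ≡_Z-equivalent to a tuple in P^r. The same then holds for shorter tuples, by repeating entries. We use two observations throughout.

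- Replacing a subtuple by one with the same type over Z and the remaining entries does not change the type of the whole tuple over Z.
- If Q represents Z over Y, then ≡_Q and ≡_Z agree on Y^r. Indeed, the parameters of any atomic formula can be replaced by their representatives.

For finite disjoint Y,Z, define

ρ(Y,Z) = |Y^r/≡_Z| + |Z^r/≡_Y|.

This function is symmetric and monotone in both arguments. By the second observation, for P⊆Y and Q⊆Z,

**(1)** ρ(P,Q)=ρ(Y,Z) if and only if P represents Y over Z and Q represents Z over Y.

In a finite structure A, the *rank* of Y is ρ(Y)=ρ(Y,A∖Y). For disjoint P,Q⊆A, a *(P,Q)-cut of A* is a set Y with

P⊆Y⊆A∖Q and ρ(Y)=ρ(P,Q).

By monotonicity, a cut restricts to a cut of every substructure containing P∪Q.

**Lemma 1 (uncrossing).** *Let Y be a (P,Q)-cut of A, and let T⊆A.*

1. *If T∩Q=∅, then ρ(T∩Y)≤ρ(T). In case of equality, Y∪T is a (P,Q)-cut.*
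2. *If T∩P=∅, then ρ(T∖Y)≤ρ(T). In case of equality, Y∖T is a (P,Q)-cut.*
3. *If P⊆T, then ρ(T∪Y)≤ρ(T). In case of equality, Y∩T is a (P,Q)-cut.*

*The (P,Q)-cuts of A are closed under union and intersection.*

*Proof.* Put Z=A∖Y. We first prove part 1. A tuple outside T∩Y has its entries in Z and Y∖T. Replace its entries in Z by representatives in Q. This shows that A∖T represents A∖(T∩Y) over T∩Y. Hence

ρ(T∩Y) = ρ(T∩Y,A∖T) ≤ ρ(T).

If equality holds, then T∩Y represents T over A∖T. Given a tuple from Y∪T, replace its entries in T by representatives in T∩Y, and then replace the whole tuple by a representative in P. Thus P represents Y∪T over Z∖T. So ρ(Y∪T)=ρ(P,Z∖T)≤ρ(Y), and Y∪T is a cut.

Part 2 is part 1 for the (Q,P)-cut Z. Part 3 is part 2 for A∖T.

If T is also a cut, then ρ(P,Q)≤ρ(T∩Y)≤ρ(T)=ρ(P,Q). So T∩Y is a cut, and by part 1 so is T∪Y. ∎

Given also P⁺,Q⁺⊆A, call E⊆A *solvable* if P∪Q∪E has a (P,Q)-cut that contains E∩P⁺ and avoids E∩Q⁺.

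**Lemma 2 (local to global).** *For every k there is b such that the following holds whenever A∈𝒞 and |P|+|Q|≤k. If every set of size at most b is solvable, then A is solvable.*

*Proof.* Call E *small* if |E|≤2r. We will take b≥2r. For small E, let 𝓛_E consist of the intersections with E of the (P,Q)-cuts of P∪Q∪E. This family is nonempty and closed under union and intersection.

First, if Y∩E∈𝓛_E for all small E, then Y is a (P,Q)-cut of A. Singletons E give P⊆Y⊆A∖Q. For x̄∈Y^r, its set of entries gives p̄∈P^r with x̄≡_Q p̄. For any z̄∈(A∖Y)^r, the set of entries of x̄z̄ then shows that x̄ and p̄ have the same type over z̄. So P represents Y over A∖Y. The other side is symmetric.

Define the following, with E ranging over small sets.

- u is a *source* if u∈P⁺, or if u belongs to all members of some 𝓛_E.
- u is a *sink* if u∈Q⁺, or if for some E containing u it belongs to no member of 𝓛_E.
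- u→v if, for some E containing u and v, every member of 𝓛_E that contains u also contains v.

The relation → is defined from the parameters P,Q by an existential formula that depends only on |P| and |Q|.

Suppose a sink is reachable from a source. By (BD), it is reachable by a path of bounded length. The endpoints, together with the small sets witnessing their status and the arcs, form an unsolvable set of bounded size. Choose b at least this bound, so that this case cannot occur.

Let Y be the set of elements reachable from sources. It contains P⁺ and avoids Q⁺. For small E, each u∈Y∩E lies in some member of 𝓛_E, because u is not a sink. The least such member is contained in Y, and so is the least member of 𝓛_E. Hence Y∩E is a union of members of 𝓛_E and belongs to 𝓛_E. So Y is the required cut. ∎

**Lemma 3.** *For every K there is L with the following property. If A∈𝒞 and X₁⊆…⊆X_L⊆A have rank at most K, then A has an (X_i,A∖X_j)-cut for some i<j.*

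*Proof.* Take b from Lemma 2 for k=rK. Colour each pair i<j by ρ(X_i,A∖X_j), which is at most K. For large L, Ramsey's theorem gives a subchain on which the colour is a constant h. Renumber it X₀,…,X_{b+1}.

Put P⁺=X₀ and Q⁺=A∖X_{b+1}. By (1), choose P⊆P⁺ and Q⊆Q⁺ with ρ(P,Q)=h and |P|+|Q|≤rK.

A set E of size at most b misses some X_{i+1}∖X_i. Then X_i splits P∪Q∪E into two parts whose ρ-value lies between ρ(P,Q)=h and ρ(X_i,A∖X_{i+1})=h. So E is solvable.

Lemma 2 gives a set Y with X₀⊆Y⊆X_{b+1} and ρ(Y)=h, as required. ∎

## 4. Arrays

Let U be a structure whose finite substructures lie in 𝒞. An *array* in U has a set of *rows* and an *entry* x_t∈U for each row x and *column* t∈ℚ. We require that the type of a tuple of entries depend only on their rows and on the order type of their columns. For a finite set S of rows, S_t is the tuple of its entries in column t.

Columns in (0,1) are *inner*. Let O be the set of entries in columns outside [0,1].

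Disjoint finite sets of rows S,T are *independent*, written S⊥T, if the type of (S_s,T_t) over O is the same for all inner s,t. Independence has two consequences.

**(I1)** If J is an open interval and the entries p̄ have columns outside J, then the type of (S_s,T_t,p̄) is the same for all s,t∈J.

This follows by applying an order automorphism to the columns.

**(I2)** Let ȳ and z̄ be tuples of inner entries from rows in S and T respectively. Their columns can be re-interleaved arbitrarily inside (0,1), keeping the order type within each tuple, without changing the type of ȳz̄ over O.

Indeed, any re-interleaving is a sequence of moves of one column of z̄ onto or off one column of ȳ. For each move, (I1) applies with all other entries as parameters.

A nonempty finite set of rows is *connected* if it has no partition into two nonempty independent sets. An *edge* is a connected set of at most r rows.

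**Lemma 4.** *If disjoint finite sets S,T are not independent, then some edge contained in S∪T meets both.*

*Proof.* Shrink S,T to a minimal dependent pair. One atomic formula witnesses dependence, so |S|+|T|≤r. Suppose S∪T splits into nonempty sets E⊥E′. Fix disjoint open intervals J,J′⊆(0,1).

Given inner s,t, use (I2) to move the entries of (S_s,T_t) from rows in E into J, and those from rows in E′ into J′. By minimality, S∩E ⊥ T∩E and S∩E′ ⊥ T∩E′. By (I1), the resulting type over O does not depend on the columns used inside J and J′. Thus S⊥T, a contradiction. ∎

So a finite set is connected exactly when the edges it contains form a connected hypergraph on it. The *components* of the array are those of the hypergraph of all edges. Finite sets of rows that meet no common component are independent. A constant row is independent of all other rows, so it is a component by itself.

**Lemma 5 (bounded diameter).** *There is Δ, depending only on 𝒞, such that any two rows of a connected set F are joined by a chain of at most Δ edges contained in F.*

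*Proof.* Take a shortest such chain e₁,…,eₙ, with rows x⁰,…,xⁿ satisfying x^{k−1},x^k∈e_k. Call e_k and e_l *far* if |k−l|≥3. No edge contained in F meets two far edges, since it would shorten the chain. By Lemma 4, e_k is independent of the union of the edges far from it.

We show that a pair of entries of x^{k−1} existentially defines a pair of entries of x^k. We will choose sets C_k of at most 2r+2 inner columns. The *block* B_k consists of the entries with row in e_k and column in C_k. Number the entries of each block. Introduce unary predicates, called *tags*, recording the number of an entry and the index of its block modulo 3. Introduce one more predicate for O.

*The basic step.* Let ∅≠S⊊e_k. Choose a minimal T⊆e_k∖S that is not independent of S. Suppose s,s′,t∈C_k, and suppose that (S_s,T_t) and (S_{s′},T_t) have different types over O. Let the atomic formula φ witness this. We claim that T_t is the only tuple z̄, with the tags assigned to T_t in B_k, that satisfies

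∃p̄∈O ¬( φ(S_s,z̄,p̄) ↔ φ(S_{s′},z̄,p̄) ).

Any other tuple with these tags consists of T′_t, for some T′⊊T, and entries w̄ from far blocks. By (I2), we can move w̄ to inner columns to the right of C_k without changing either truth value. Since S⊥T′, the two truth values are then equal by (I1). This proves the claim.

The three types of (S_s,T_t) over O, for s<t, s=t and s>t, are not all equal. There are two cases.

- **Case I.** The types for s<t and s>t differ. Then S_s and S_{s′} define T_t for any chosen t strictly between s and s′.
- **Case II.** Those two types agree, and the type for s=t differs from them. Then, for s≠s′, the tuples S_s and S_{s′} define both T_s and T_{s′}.

*Crossing an edge.* Start with S={x^{k−1}}, known in two inner columns. While Case II applies, enlarge S to S∪T, keeping the same two columns.

If Case I occurs, use it to define one row in 2r columns, and restart with S consisting of that row. From then on, each step enlarges S and loses at most the two extreme known columns. At most r−1 such steps are needed.

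Either way, we end with all of e_k known in at least two columns. Let C_k be the set of columns used.

*The path.* We obtain pairs u₀,…,uₙ, where u_k consists of entries of x^k in distinct inner columns. We also obtain existential formulas θ_k such that u_k is the unique solution of θ_k(u_{k−1},·). This holds in the finite substructure consisting of the blocks and the chosen witnesses from O. All θ_k come from a finite list that depends only on the signature.

Rows in far edges are independent and nonconstant, so their inner entries are distinct. For each k divisible by 3 with k+3≤n, we can therefore mark the first element of u_k unambiguously with a predicate naming the composition of θ_{k+1}, θ_{k+2} and θ_{k+3}.

One fixed existential formula says "apply the formula named on the first coordinate". In its digraph, the marked pairs u₀,u₃,… are distinct, and each has the next pair as its only successor. By (BD), n is bounded. ∎

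## 5. Patterns and balanced cuts

Let G be the group of order automorphisms of ℚ. A *pattern* in U consists of symbols ω of finite arities and a value in U for every *term* ω(i₁,…,i_k) with rational *arguments*. We require that the type of a tuple of terms be unchanged when G acts on the arguments. Distinct terms may have the same value.

A pattern gives an array whose rows are its terms. Fix an order isomorphism π from the lexicographic product ℚ×ℚ to ℚ, and set

ω(i₁,…,i_k)_t = the value of ω(π(i₁,t),…,π(i_k,t)).

Each column has the same types as the original pattern. Changing the column acts as an infinitesimal shift of all arguments. The definition gives three facts.

- **(P1)** G preserves independence, and hence permutes the components.
- **(P2)** If no argument of a term in S is an argument of a term in T, then S⊥T. Terms without arguments are constant rows.
- **(P3)** Suppose no component meets both tuples of terms x̄ and z̄. Then adding a sufficiently small ε, positive or negative, to all arguments of x̄ does not change the type of x̄z̄.

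**Lemma 6.** *All terms in a connected set F with |F|≥2 have an argument in common.*

*Proof.* Suppose not. By (P2), every term in F has an argument. Let i₁<…<i_m be all the arguments that occur.

Starting from F₀=F, repeatedly increase one argument slightly, wherever it occurs. Do this in the cyclic order 1,…,m,1,…, always keeping the jth argument below the original i_{j+1}. Let Fₙ be the set obtained after n moves.

Each Fₙ is connected by (P1). Consecutive sets intersect, since some term lacks the argument being moved. So F₀∪…∪Fₙ is connected.

If terms of F_a and F_b share an argument, then |a−b|<m. By (P2), the terms of any edge are linked by shared arguments. So an edge contained in this union can meet both F_a and F_b only if |a−b|<rm. A chain of such edges from F₀ to Fₙ therefore has length at least n/(rm). For large n this contradicts Lemma 5. ∎

Fix a unary symbol a, and let H_i be the component of a(i). By Lemma 6, every term in H_i has the argument i. Hence the H_i are pairwise disjoint. Also gH_i=H_{g(i)} for g∈G. For an open interval J, write H_J for the union of the H_i with i∈J.

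**Lemma 7 (sliding).** *Let g∈G. If all terms of x̄ and gx̄ lie in H_J, and no term of z̄ does, then (x̄,z̄) and (gx̄,z̄) have the same type.*

*Proof.* Write x̄[s̄] for the result of replacing the distinct arguments of x̄, in order, by s₁<…<s_m. This tuple lies in H_J exactly when certain coordinates of s̄ lie in J. These s̄ form an open convex set C⊆ℚ^m.

Consider the finitely many hyperplanes s_j=c, where c is an argument of z̄. The type of (x̄[s̄],z̄) depends only on the position of s̄ relative to them. For s̄∈C, (P3) shows that the type is unchanged by adding ±ε(1,…,1) for small ε.

It therefore suffices to compare points of C that lie on none of the hyperplanes. After a small perturbation, the segment between two such points crosses the hyperplanes one at a time. At a crossing point s̄, the points s̄±ε(1,…,1) lie on opposite sides and give the same type. So the type is constant on C. ∎

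**Lemma 8 (finitely many types).** *Let H be a component of any array, and let t be a column. The tuples x̄_t with x̄∈H^r have finitely many types over the entries in the other columns.*

*Proof.* We may take t=1/2. Suppose that tuples x̄^l, for l∈ℕ, have pairwise different types. Fix a row a∈H. By Lemma 5, there are connected sets F^l of bounded size that contain a and x̄^l. Choose the following witnesses.

- For each partition of F^l into two nonempty parts, choose an atomic formula and parameters from O that witness dependence.
- For each l<m, choose an atomic formula and parameters outside column t that distinguish x̄^l_t from x̄^m_t.

Only the order type of the columns matters. So all parameter columns can be taken from {−r,…,−1}∪{2,…,r+1}.

Enumerate each F^l, starting with a. By the pigeonhole principle and Ramsey's theorem, pass to a subsequence on which the following do not depend on l or m: the size of F^l, the positions of x̄^l in it, the witnessing formulas, and the parameter columns.

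For any column c, name the entries of the relevant rows as follows:

- a(c), for the row a;
- f_j(c,l), for the other rows of F^l;
- p_j(c,l), for the rows of the dependence parameters;
- z_j(c,l,m), for the rows of the distinguishing parameters, with z_j(c,l,m)=a(c) when l≥m.

Apply the standard extraction of indiscernibles, by Ramsey's theorem and compactness, to the indices l,m. It gives a structure with elements bearing these names for rational l,m. Types there depend only on the order type of the columns and the order type of the indices. Every finite tuple has the type of an original tuple with the same order types. In particular, all finite substructures lie in 𝒞, the chosen witnesses keep their properties, and the names form a pattern.

Let H′_i be the component of a(i) in this new pattern. Put J=(0,1), and fix rationals m>l>r+1. The witnessing p-terms and z-terms have no argument in J, so they lie outside H′_J.

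Let F′ consist of a(t) and the terms f_j(t,l). We claim that F′⊆H′_t. Otherwise split F′ into S=F′∩H′_t and a nonempty remainder T. The only argument of T in J is t, so T lies outside H′_J. By Lemma 7, we can move the argument t of S anywhere in J without changing the type over T and the p-terms. This contradicts the dependence witness for this partition.

So the subtuple x̄(t,l) of F′ corresponding to x̄^l lies in H′_t. By (P1), so does x̄(t,m). Lemma 7 says that they have the same type over the witnessing z-terms. This contradicts the choice of those terms. ∎

**Lemma 9 (balanced cuts).** *There is N such that, whenever A∈𝒞 and W⊆A has size at least N, there are P,Q and a (P,Q)-cut Y of A with*

|P|<|W∩Y| *and* |Q|<|W∖Y|.

*Proof.* Otherwise take a nonprincipal ultraproduct of counterexamples (Aₙ,Wₙ) with |Wₙ|≥n. By the Ehrenfeucht–Mostowski construction, there is an elementarily equivalent structure (U,W) that is the Skolem hull of an indiscernible sequence (a(i) : i∈ℚ) of distinct elements of W. Its finite substructures lie in 𝒞. The Skolem terms form a pattern whose values exhaust U.

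Put J=(−∞,0). Let Y be the set of values of terms in H_J, and let Z be the set of values of all other terms.

These sets are disjoint. Indeed, if x∈H_J and z∉H_J had the same value, independence would make x a constant row. A constant row is a component by itself, whereas H_i contains the nonconstant row a(i). Both Y and Z contain infinitely many elements of W.

By Lemma 7, each r-tuple from H_J has the same type over Z as a tuple from H_{−1}∪…∪H_{−r}. By Lemma 8, a finite subset of H_i represents H_i over all terms outside H_i. Here we use independence to move those other terms into a different column. Replacing subtuples one component at a time gives a finite P that represents Y over Z.

The type of a tuple from Z over Y is then determined by its type over P. So some finite Q represents Z over Y.

Choose P⁺⊆W∩Y of size |P|+1 and Q⁺⊆W∩Z of size |Q|+1. By (1), every finite subset of U is solvable. Take b from Lemma 2 for k=|P|+|Q|. The following statement is first-order:

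> There are P,Q,P⁺,Q⁺ of these sizes, with P∩Q=∅ and P⁺,Q⁺⊆W, such that every set of size at most b is solvable.

It therefore holds in some (Aₙ,Wₙ). Lemma 2 gives the required cut there, a contradiction. ∎

## 6. From balanced cuts to well-quasi-ordering

A *decomposition* of a nonempty finite structure A is a family 𝒯 of nonempty subsets forming a binary tree. Its root is A, its leaves are the singletons, and each non-leaf is the disjoint union of its two children. Its *width* is the largest rank of a member.

**Lemma 10.** *There is K such that every nonempty A∈𝒞 has a decomposition of width at most K.*

*Proof.* Let w(X) be the least size of a set that represents A∖X over X. Then w(A)=0, and w is bounded on singletons in terms of the signature. Take N as in Lemma 9 and at least this bound.

If w(X)≤N, then by (1) the rank of X is bounded in terms of N and the signature. So it suffices to split each X with |X|≥2 and w(X)≤N into two nonempty parts with w≤N.

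If w(X)<N, split off any element x. This works because w(X∖{x})≤w(X)+1.

If w(X)=N, take a representing set W of size N, and apply Lemma 9 to obtain P,Q,Y. Given a tuple outside X∩Y, first replace its entries outside X by representatives in W. Then replace its entries outside Y by representatives in Q. This shows that

w(X∩Y) ≤ |W∩Y|+|Q| < N.

Symmetrically, w(X∖Y)<N. Neither part can equal X, so both are nonempty. ∎

**Lemma 11 (linked decompositions).** *Every nonempty A∈𝒞 has a decomposition 𝒯 of width at most K with the following property. If X′⊆X are members and Y is an (X′,A∖X)-cut, then some member T with X′⊆T⊆X has ρ(T)≤ρ(Y).*

*Proof.* Let n_k count the members of rank at least k. Let m_k count the parent–child pairs in which both members have rank at least k. Among decompositions of width at most K, choose 𝒯 to minimize

(n_K, m_K, n_{K−1}, m_{K−1}, …, n₁, m₁)

lexicographically. Suppose X′,X,Y violate the conclusion. All (X′,A∖X)-cuts have the same rank h.

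Say that Y *crosses* T if they intersect and neither contains the other. Choose the cut Y to cross as few members as possible. A crossed member T is contained in X, and it either contains X′ or is disjoint from X′. Its *corners* are T∩Y and T∪Y in the first case, and T∩Y and T∖Y in the second.

*Both corners have smaller rank than T.* Otherwise Lemma 1 gives a cut Y′ among Y∪T, Y∩T and Y∖T. This cut does not cross T. We check that it crosses no member S that Y did not cross.

- If Y⊆S, then T⊆S, and so Y′⊆S.
- If S is contained in or disjoint from Y, then T is not contained in S. So S is contained in or disjoint from T, and hence contained in or disjoint from Y′.

This contradicts the choice of Y.

*A new decomposition.* Let 𝒯′ consist of the nonempty sets of the following forms, for T∈𝒯:

- T∩Y;
- T∪Y, when T⊇X′;
- T∖Y, when T∩X′=∅.

The sets of the first form decompose Y. The others arise from 𝒯 by making X′ a leaf, deleting the elements of Y∖X′, and replacing X′ by Y. So 𝒯′ is a decomposition. Its members are the uncrossed members of 𝒯, the corners, and Y.

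Let μ be the maximum of h+1 and the ranks of the crossed members. Then μ≤K. The corners and Y have rank below μ. So for k≥μ, the members of 𝒯′ of rank at least k are exactly the uncrossed members of 𝒯 of rank at least k.

Consider a parent–child pair S⊋S′ of 𝒯′ with both ranks at least μ. We claim that it is also such a pair in 𝒯. Otherwise some crossed T lies between them. Then Y⊆S, and S′ is contained in or disjoint from Y. In the first case Y lies between S′ and S. In the second case a corner of T does. Its rank is below μ, so it lies strictly between them, which is impossible.

Hence neither n_k nor m_k increases for k≥μ. If a crossed member has rank μ, then n_μ decreases.

Otherwise μ=h+1 and all crossed members have rank at most h. The members between X′ and X have rank greater than h, so none is crossed and none equals Y. Thus Y lies strictly between two consecutive ones, and m_μ decreases. Both cases contradict the choice of 𝒯. ∎

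We use the following consequence of Robertson and Seymour's lemma on trees. It appears in [16, §3], stated for the edges above the nodes.

> **Tree lemma.** Consider a countable forest of finite rooted trees in which every non-leaf has a left and a right child. Let λ map its nodes to a finite set of integers. Let ≼ be a quasi-order on the nodes with no infinite strictly descending sequence. Assume that T≼S whenever S is an ancestor of T, λ(T)=λ(S), and λ≥λ(S) along the path between them.
>
> If the leaves are WQO and the roots are not, then there is an infinite antichain of non-leaves whose left children form a nondecreasing sequence and whose right children form a nondecreasing sequence.

**Proof of Theorem B, (c) ⇒ (b).** Take a sequence of nonempty members of 𝒞 labelled from a WQO. Give each a decomposition from Lemma 11. Take L from Lemma 3 for K.

*Weights.* For a node T in the decomposition of A, consider its nearest proper ancestor of rank at most ρ(T). If this ancestor exists and has rank exactly ρ(T), call it the *predecessor* p(T). Call T a *break* if p(T) exists and

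ρ(T,A∖p(T)) < ρ(T).

Let β(T) count the breaks among T,p(T),p(p(T)),….

We claim that β(T)<L. Otherwise apply Lemma 3 to L of these breaks X₁⊊…⊊X_L. It gives an (X_i,A∖X_j)-cut of rank

ρ(X_i,A∖X_j) ≤ ρ(X_i,A∖p(X_i)) < ρ(T).

All nodes between X_i and X_j have rank at least ρ(T), so this contradicts Lemma 11. Set λ(T)=Lρ(T)+β(T).

*The quasi-order.* Working from the root down, choose colourings c_T:T^r→{1,…,K} whose colour classes are the classes of ≡_{A∖T}. If p(T) exists and T is not a break, then ≡_{A∖T} and ≡_{A∖p(T)} agree on T^r. In that case let c_T be the restriction of c_{p(T)}.

Put T≼S if some embedding of the substructure T into the substructure S preserves these colours and does not decrease labels. Nodes of any bounded size are WQO, since finite products and finite unions of WQOs are WQO. So the leaves are WQO, and there is no infinite strictly descending sequence.

Suppose T and its proper ancestor S satisfy the condition on λ in the tree lemma. Then S is an iterated predecessor of T, and no break occurs before S is reached. So c_T is the restriction of c_S, and T≼S.

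*Composition.* Let T have children T₁,T₂. For x̄∈T^r, record which positions lie in T₁. Also record the c_{T₁}- and c_{T₂}-colours of the two subtuples, padding a nonempty subtuple by repeating its last entry.

Replacing one subtuple at a time shows that this record determines the type of x̄ over A∖T. It therefore determines both c_T(x̄) and the type of x̄. Call the resulting partial function on records the *table* of T. There are finitely many tables.

If T and S have the same table, T₁≼S₁ and T₂≼S₂, then the union of the two embeddings preserves records. It therefore witnesses T≼S.

So the antichain in the tree lemma cannot exist, and the roots are WQO. This gives a labelled embedding of an earlier structure of the sequence into a later one. ∎

## 7. Long paths give undecidability

A *Petri net with data D* has finitely many places and transitions. A token is a pair consisting of a place and an element of D. A marking is a finite multiset of tokens. A transition consumes tokens (p_i,u_i) and produces tokens (q_j,v_j), where the values of the variables u_i,v_j must satisfy a quantifier-free guard.

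The paths given by Theorem B may consist of overlapping tuples, and adding elements may create shortcuts. We handle this by using a verified distance n to run an exact computation that verifies distance n+1.

**Lemma 12.** *Suppose the age of a finite-signature reduct of D has long paths. From a deterministic two-counter machine M, started with zero counters, one can compute a net with the following properties. It starts with one token of arbitrary value and has a place* halt.

1. *If M halts, then the runs have bounded length, and some run in which all markings are sets marks* halt.
2. *If M does not halt, then* halt *is never marked, and markings of unbounded size are reachable.*

*Proof.* Fix a formula θ on d-tuples that witnesses long paths. Let Λ be the power set of its extra predicates. Then θ defines a digraph Γ on (Λ×D)^d, where the extra predicates are read from the labels. For finite V⊆Λ×D, let Γ[V] be the subgraph induced on V^d.

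We describe the net as a nondeterministic program that may block. One token holds the control state. A register or a set of labelled values is stored on one place per label. The program can guess a labelled value, read some member of a stored set, and test quantifier-free conditions on registers.

At *stage n≥1*, it stores:

- a set V with |V|≤d(n+1), in a reference copy and a fixed number of working copies;
- tuples s,t∈V^d at distance exactly n in Γ[V];
- a fixed number of counters, each a pair of places c,c̄ holding n tokens in total.

The value of a counter is the number of tokens on c, and the data on these tokens are ignored. The size of the working copies is stored as the sum of 3d counters. Stage 1 is set up by guessing distinct s,t with an arc from s to t.

*Exact zero tests.* To test c=0, guess a walk from s to t using the reference copy, and move one token from c̄ to c at each step. Then guess another such walk, moving one token back at each step.

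Each walk has at least n steps. So the procedure can finish only if c was zero, and then it restores the counter. If c is zero, it can finish by using shortest walks. The test c̄=0 is symmetric.

Using several counters as digits in base n+1, the program can count exactly up to any fixed polynomial in n. It can also loop exactly once through a working copy. To do so, it moves the known number of tokens one by one to auxiliary places, and then moves them back. Separate working copies allow nested loops.

*Passing to stage n+1.* Guess t′ with an arc from t to t′. Add its entries to the working copies, using loops to avoid duplicates and updating the size. This gives a set V′ with |V′|≤d(n+2)≤3dn. The reference copy is unchanged, so zero tests remain exact.

Now verify that t′ is not within distance n of s in Γ[V′], using Immerman–Szelepcsényi inductive counting [17]. Let N_i be the number of tuples within distance i of s, so that N₀=1. Given N_i, test whether a tuple v is within distance i+1 as follows.

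1. Loop through all u∈(V′)^d. Either skip u, or confirm it by guessing a walk of length at most i from s to u.
2. Block unless exactly N_i tuples were confirmed.
3. Answer yes exactly when some confirmed u equals v or has an arc to v.

Every execution that does not block gives the correct answer, and some execution does not block. Looping over v computes N_{i+1}. The whole test uses a fixed number of registers, nested loops and polynomially bounded numbers.

If the test succeeds, then t′ is at distance exactly n+1. Clear the auxiliary counters, add the new entries to the reference copy, replace t by t′, and add one token to every c̄. This establishes stage n+1.

Every execution of a stage has length bounded in terms of n. Any given stage can be reached by guessing the successive vertices of a sufficiently long shortest path in a labelled finite substructure of D.

*Simulating M.* After each change of stage, perform one step of M on two reserved counters. Their capacity always suffices. If M halts, mark *halt* and stop.

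The simulation is exact in every run. Since D is infinite, the counter tokens can be given pairwise distinct values, and then all markings are sets. Both assertions follow. ∎

**Proof of Corollary C.** If the age is not ∀-WQO, it has long paths by Theorem B. Lemma 12 then gives undecidability of coverability and boundedness.

By homogeneity, a marking has finitely many successors up to automorphism. By König's lemma, arbitrarily long runs therefore yield an infinite run. So the net terminates exactly when M halts. ∎

**Proof of Theorem A, 2 ⇒ 3.** A sentence ∃x̄ φ, with φ quantifier-free, is true exactly when the automaton accepting the one-letter words that satisfy φ is nonempty. So the existential theory is decidable.

Suppose D is not tame. By Theorem B, Lemma 12 applies. We build a monadic quantifier-free automaton that reads runs of the net backwards.

Its letters are the transitions of the net and two extra transitions. The transition *init* only produces the initial token. The transition *fin* only consumes a token from *halt*. The input variables carry the values of the transition variables.

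Nullary control states check that the word consists of *fin*, then net transitions, then *init*. The initial sentence is the first control state, and the only final state is the last control state. There is also a unary state p for each place.

Consider a letter that consumes the tokens (p_i,u_i) and produces the tokens (q_j,v_j). The rule for the control state requires the next control state, the guard, pairwise distinctness of the consumed tokens, and all atoms p_i(u_i). The rule for p(y) is

( ⋁_{j : q_j=p} y=v_j ) ∨ ( p(y) ∧ ⋀_{i : p_i=p} y≠u_i ).

In an accepting run, let M_k be the set of tokens (p,a) such that p(a) holds in I_k. The rules ensure that the kth letter can fire from any marking containing M_k, and that the result contains M_{k−1}. The last M_k is empty. So the reversed word fires from the empty marking, and the net can mark *halt*.

Conversely, take a run that marks *halt* and in which all markings are sets. Add *init* at the start and *fin* at the end. Its markings, in reverse order, give an accepting run of the automaton.

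Thus the automaton is nonempty exactly when M halts, contradicting condition 2. ∎

## 8. The decision procedure

The implication 1 ⇒ 2 of Theorem A is trivial. We prove 3 ⇒ 1 and the assertion about invariants.

Let 𝒜 be monadic and existential. Let 𝒞 be the age of the reduct of D to the symbols used by 𝒜. Membership in 𝒞 is decidable from the existential theory.

A *configuration* is a pair (B,I), where B∈𝒞 and I interprets the states in B. Put (B,I)≤(B′,I′) if some embedding B→B′ preserves all true state atoms. Since D is tame and the states are monadic, this is a WQO.

Let R₀ be the set of configurations satisfying ι. Obtain R_{n+1} from Rₙ by adding every (B,J) that follows in one step from some (B,I)∈Rₙ. In this step, inputs and quantifiers range over B. Membership in Rₙ is decidable by finite search. Each Rₙ is upward closed, because the formulas are existential and positive in the states.

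*Finite bases are computable.* The set R₀ is generated by configurations with at most |ι| elements. Suppose Rₙ is generated by configurations with at most m elements, and consider a step from (B,I)∈Rₙ to (B,J).

Choose a generating configuration (B₀,I₀) embedded in (B,I). Enlarge B₀ to B₁⊆B by adding the input values and the existential witnesses for the rules of the atoms true in I₀. Then (B₁,I₀)∈Rₙ, and it has a step to the restriction of J to B₁. Moreover,

|B₁| ≤ m+|x̄|+(m+1)|𝒜|.

So a finite basis of R_{n+1} can be found by enumeration.

*Termination and correctness.* An increasing sequence of upward closed subsets of a WQO stabilizes. Comparing bases, we find n with R_{n+1}=Rₙ. The sequence is constant from then on. Call its final value R.

A run over a finite substructure of D is also a run over D. Conversely, keeping only the inputs and the necessary witnesses reduces an accepting run over D to one over a finite substructure. So 𝒜 is nonempty exactly when R contains a configuration in which no non-final state holds. This property is downward closed, so it can be checked on the basis of R.

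*The invariant.* For each basis element, take the existential sentence that describes its finite structure and its true state atoms. Let Inv be the disjunction of these sentences. It is existential and positive in the states.

Over D, the sentence ι entails Inv. The witness argument above shows that every transition preserves Inv. If 𝒜 is empty, every disjunct contains a non-final state atom, so Inv excludes acceptance. This completes the proof of Theorem A. ∎
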